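\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{fact*}{Fact}
\theoremstyle{remark}
\newtheorem*{claim*}{Claim}
\newtheorem*{rem*}{Remark}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbX}{\mathbb{X}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}

\begin{document}

\title{On the type of Bernoulli shifts on finitely many symbols}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every conservative non-singular Bernoulli shift on a finite alphabet is of type ${\rm II}_1$ or of stable type ${\rm III}_1$, with no assumption on the marginals. The same holds over every amenable group which is not locally finite, and over every group with one end if the marginals are bounded away from zero. An example shows that this last condition cannot be removed.
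\end{abstract}
\maketitle

\subsection{Introduction}

A non-singular Bernoulli shift is the shift on $A^{\bbZ}$ together with a product measure $P=\prod_kP_k$ whose null sets it preserves. Krengel and Weiss asked which Krieger types such a shift can have.

Hamachi \cite{Ham} found a shift of type ${\rm III}$ on two symbols, and Kosloff \cite{Ko1} constructed one of type ${\rm III}_1$. Conservative shifts were later shown to be of type ${\rm II}_1$ or ${\rm III}_1$ when there are two symbols and $P_k$ is constant on a half line \cite{Ko2,DL}, and then when $A$ is finite and the \emph{Doeblin condition} $\inf_{k,a}P_k(a)>0$ holds \cite{BKV,Av}. On infinite alphabets the types ${\rm II}_\infty$ and ${\rm III}_\lambda$, $0\le\lambda\le1$, all occur \cite{KS,BV1}.

For two symbols, Bj\"orklund, Kosloff and Vaes \cite[Theorem B]{BKV} determined the type except when $P_k(0)$ tends to $0$ or to $1$. In that case they obtained type ${\rm III}$ and left the subtype open. Berendschot and Vaes gave an example of type ${\rm III}_1$ in this case \cite[Theorem E]{BV1}, and proved that every conservative Bernoulli shift over $\bbZ$ is weakly mixing \cite{BV2}. Kosloff and Soo \cite[Questions 1 and 2]{KS} asked whether a shift on finitely many symbols can be of type ${\rm III}_\lambda$ with $\lambda<1$, and which types are possible when $P_k(0)\to0$.

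We answer both questions: a conservative shift on finitely many symbols is of type ${\rm III}_1$ unless $P$ is equivalent to an i.i.d.\ measure. The proof covers all amenable groups which are not locally finite. Under the Doeblin condition we also prove that conservativity implies weak mixing over every countable group, and we determine the type over groups with one end. For non-amenable groups these results were known under stronger recurrence hypotheses \cite[Theorems A and C]{BKV}. Section \ref{sec:example} shows that they fail if both amenability and the Doeblin condition are dropped.

\subsection{Preliminaries}

Let a countably infinite group $G$ act on a standard probability space $(X,P)$ by non-singular maps $T_gx=gx$. For an invertible non-singular map $\theta$ write $\theta'=\frac{dP\circ\theta}{dP}$. The action is \emph{conservative} if $\sum_gT_g'=\infty$ a.e. For $G=\bbZ$ this is the usual notion, by Hopf's criterion. Call $W\subset G$ \emph{negligible} if $\sum_{g\in W}T_g'<\infty$ a.e. For a conservative action, $G$ is not a finite union of negligible sets.

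Every $\theta$ as above acts on $\Omega=X\times\bbR$ by its \emph{Maharam extension}
\[
\theta(x,t)=(\theta x,\,t+\log\theta'(x)).
\]
An action is \emph{weakly mixing} if its product with every ergodic probability preserving action is ergodic. An ergodic action is of type ${\rm II}_1$ if it has an equivalent non-atomic invariant probability. It is of type ${\rm III}_1$ if the action on $\Omega$ is ergodic, or equivalently if its ratio set is $[0,\infty)$. It is of \emph{stable type} ${\rm III}_1$ if the action on $\Omega$ is weakly mixing.

\textbf{Notation}: For $z=(x,t)$ write $z+r=(x,t+r)$. We give $\Omega$ the probability $m=P\times\frac12e^{-|t|}dt$ and set
\[
\rho(g,z):=\frac{dm\circ g}{dm}(z)=\frac{\varphi(t+\log T_g'(x))}{\varphi(t)},\qquad\varphi(u)=\min\{1,e^{2u}\}.
\]
Since $\varphi(u)\le e^u$, we have $\sum_{g\in W}\rho(g,z)<\infty$ a.e.\ for negligible $W$. The following fact is Maharam's theorem \cite{Mah}, whose proof we recall for general $G$.

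\begin{fact*}
If the action is conservative then $\sum_g\rho(g,z)=\infty$ for a.e.\ $z$.
\end{fact*}
\begin{proof}
It suffices to show that the invariant set $X_1=\{x:T_g'(x)\to0\text{ as }g\to\infty\}$ is null. Let $X_2=\{x\in X_1:\sup_gT_g'(x)=1\}$. On $X_1$ the invariant function $N(x)=\#\{g:gx\in X_2\}$ counts the maxima of $g\mapsto T_g'(x)$, so $1\le N<\infty$. A change of variables gives $\int_{X_2}N^{-1}\sum_gT_g'\,dP=P(X_1)$. Conservativity forces $P(X_2)=0$, and so $P(X_1)=0$.
\end{proof}

For $v:G\to\bbR$ put $\cE_v(g)=\sum_h|v(gh)-v(h)|^2$. The group has \emph{one end} if every $S\subset G$ with $\cE_{1_S}(g)<\infty$ for all $g$ is finite or cofinite. It is \emph{locally finite} if all its finitely generated subgroups are finite.

\subsection{The shift on the product space}

Let $A$ be a finite set with $|A|\ge2$, let $\bbX=A^G$, and let $(gx)_h=x_{g^{-1}h}$. Let $P=\prod_gP_g$, where all $P_g(a)$ are positive. This is no restriction, since non-singularity forces the $P_g$ to have a common support. Using the Euclidean norm of $\bbR^A$, put
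\[
\Delta(g)=\sum_h\bigl\|\sqrt{P_{gh}}-\sqrt{P_h}\bigr\|^2 .
\]

\begin{claim*}[Kakutani \cite{Kak}]
Product measures $\prod P_h$ and $\prod Q_h$ with $P_h\sim Q_h$ are equivalent if and only if $\sum_h\|\sqrt{Q_h}-\sqrt{P_h}\|^2<\infty$. In that case the density is $\prod_hQ_h(x_h)/P_h(x_h)$, and the $P$-integral of its square root is $\prod_h(1-\frac12\|\sqrt{Q_h}-\sqrt{P_h}\|^2)$.
\end{claim*}

So the shift is non-singular exactly when $\Delta$ is finite, and then
\[
T_g'(x)=\prod_h\frac{P_{gh}(x_h)}{P_h(x_h)}\quad\text{a.e.}
\]
A \emph{local map} $\theta$ permutes the patterns on some finite set $H\subset G$ and keeps the other coordinates. An example is the transposition $\sigma_{hk}$ of two coordinates. By the formula for $T_g'$, for $z=(x,t)$ and $s\in G$,
\begin{equation}\label{eq:local}
s\theta z=\bigl(s\theta x,\ t+\log T_s'(x)+r_\theta(s,x)\bigr),\qquad
r_\theta(s,x)=\sum_{h\in H}\log\frac{P_{sh}((\theta x)_h)}{P_{sh}(x_h)}.
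\end{equation}
Almost sure identities are understood on a conull set which is invariant under $G$ and under the countably many local maps.

\section{Conservative shifts are of type ${\rm II}_1$ or ${\rm III}_1$}

\subsection{Statement of the main theorem}

\begin{thm}\label{thm:Z}
Let $A$ be finite, and let the shift on $(A^{\bbZ},\prod_kP_k)$ be non-singular and conservative. If $\sum_k\|P_k-\nu\|^2<\infty$ for some strictly positive probability vector $\nu$, then $P\sim\nu^{\bbZ}$ and the shift is of type ${\rm II}_1$. In every other case it is of stable type ${\rm III}_1$.
\end{thm}

This is the case $G=\bbZ$ of the following theorem.

\begin{thm}\label{thm:G}
Let $A$ be finite, and let the shift action of $G$ on $(A^G,\prod_gP_g)$ be non-singular and conservative. Assume that
\begin{enumerate}
\item[(a)] $G$ is amenable, or
\item[(b)] $\inf_{g,a}P_g(a)>0$.
\end{enumerate}
Then the action is weakly mixing. Assume further that $G$ is not locally finite in case {\rm(a)}, and that $G$ has one end in case {\rm(b)}. If $\sum_g\|P_g-\nu\|^2<\infty$ for some strictly positive probability vector $\nu$, then $P\sim\nu^G$ and the action is of type ${\rm II}_1$. In every other case it is of stable type ${\rm III}_1$.
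\end{thm}

\begin{rem*}
Infinite locally finite groups have shifts of all types on two symbols, and groups with infinitely many ends have shifts of type ${\rm III}_\lambda$ with $\lambda<1$ \cite{BKV}. In particular Theorem \ref{thm:G} identifies exactly the amenable groups for which the dichotomy holds.
\end{rem*}

\textbf{Sketch of the proof}: As in \cite{Ko3,Da,BKV}, we first show that invariant functions of the Maharam extension are invariant under transpositions. If such a function depends on $t$, then few pairs of sites can have slightly different marginals. The difficult case is that of a symbol whose probability tends to zero. This probability must then decrease by jumps, so its level sets have small boundary. A Poincar\'e inequality shows that such sets contain few $g$ with $\Delta(g)$ small, and this contradicts conservativity.

In the rest of this section the action is non-singular and conservative.

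\subsection{Radon--Nikodym derivatives of the shift}

In this subsection $G$ is amenable. The first lemma is a Poincar\'e inequality on arbitrary finite sets. The trace bound in its proof is the dimension count of Cheeger and Gromov \cite{CG}.

\begin{lem}\label{lem:poincare}
Let $v:G\to\bbR$, let $U\subset G$ be finite and non-empty, and let $k\in G$. If $\bar v$ is the mean of $v$ on $Uk$, then
\[
\sum_{u\in U}|v(uk)-\bar v|^2\le2\max_{u\in U}\cE_v(u).
\]
\end{lem}
\begin{proof}
Assume that $N=|U|\ge2$ and that the right side is finite. Let $V\subset\bbR^U$ be the space of vectors with sum zero. For $f:G\to\bbR$ let $\nabla f(k)$ be the orthogonal projection of $(f(uk))_{u\in U}$ on $V$. Let $Q$ be the orthogonal projection of $\ell^2(G;V)$ on the closure of the space of square summable functions of the form $\nabla f$. This space is invariant under right translations, so all diagonal blocks of $Q$ equal one positive operator $Q_0$ on $V$.

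For finite $E\subset G$, the restriction of $\nabla f$ to $E$ depends only on $f|_{UE}$. Hence the positive contraction $1_EQ1_E$ has rank at most $|UE|$, and $|E|\operatorname{tr}Q_0\le|UE|$. Taking F\o lner sets gives $\operatorname{tr}Q_0\le1$.

Let $a\in V$ be a unit vector and let $f$ be its extension by zero to $G$. Then $\nabla f(e)=a$ and $\|\nabla f\|^2\le N$, so
\[
1=\langle Q(\delta_e\otimes a),\nabla f\rangle^2\le N\langle Q_0a,a\rangle .
\]
Thus each of the $N-1$ eigenvalues of $Q_0$ is at least $1/N$. Their sum is at most $1$, so $\|Q_0\|\le2/N$. For a unit vector $a\in V$ we now have
\[
\langle\nabla v(k),a\rangle^2=\langle\nabla v,Q(\delta_k\otimes a)\rangle^2\le\frac2N\|\nabla v\|^2\le\frac2N\sum_h\sum_{u\in U}|v(uh)-v(h)|^2 .
\]
Take the supremum over $a$.
\end{proof}

Put $G_L=\{g:\Delta(g)\le L\}$ for $L\ge1$. Since $\sqrt\Delta$ is subadditive,
\begin{equation}\label{eq:ball}
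G_L\cup G_Lh\subset G_{c_hL},\qquad c_h=2+2\Delta(h).
\end{equation}
Also, if $f\ge0$ and $\sum_{g\in G_L}f(g)\le ML$ for all $L\ge1$, then
\begin{equation}\label{eq:sum}
\sum_gf(g)e^{-\Delta(g)/2}\le M\sum_{L=1}^\infty Le^{-(L-1)/2}\le7M.
\end{equation}

Part (2) of the next lemma appears in \cite[Section 3]{BKV} for two symbols, under the assumption that the right shift is also non-singular. That assumption can fail \cite{AK}.

\begin{lem}\label{lem:negligible}
Let $a\in A$.
\begin{enumerate}
\item If $\sum_{g\in W}P_g(a)^2e^{-\Delta(g)/2}<\infty$, then $W$ is negligible.
\item For $h\in G$ and $\epsilon>0$, the set $\{g:|\log(P_{gh}(a)/P_g(a))|>\epsilon\}$ is negligible.
\end{enumerate}
\end{lem}
\begin{proof}
Put $v(g)=\sqrt{P_g(a)}$, so that $\cE_v\le\Delta$. For finite $U\subset G_L$, Lemma \ref{lem:poincare} applied to $U\cup Uh$ gives $\sum_{g\in U}|v(gh)-v(g)|^2\le8c_hL$. By \eqref{eq:sum},
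\begin{equation}\label{eq:right}
\sum_g|v(gh)-v(g)|^2e^{-\Delta(g)/2}<\infty\quad\text{for every }h\in G.
\end{equation}

We have $\sum_gP_g(a)=\int_{[x_e=a]}\sum_gT_g'\,dP=\infty$. By the Borel--Cantelli lemma, the cylinders $B=[x_h=a\text{ for all }h\in H]$ with $|H|=4$ cover almost all of $\bbX$. For such $B$, Kakutani's formula and the inequality of the means give
\begin{align*}
\int_B\sqrt{T_g'}\,dP&\le e^{4-\Delta(g)/2}\prod_{h\in H}v(gh)\le e^{4-\Delta(g)/2}\cdot\frac14\sum_{h\in H}v(gh)^4\\
&\le e^{4-\Delta(g)/2}\Bigl(8v(g)^4+2\sum_{h\in H}|v(gh)-v(g)|^2\Bigr).
\end{align*}
By \eqref{eq:right} and the hypothesis of (1), this is summable over $W$. Hence $\sum_{g\in W}\sqrt{T_g'}<\infty$ a.e., which proves (1).

On the set in (2) we have $|v(gh)-v(g)|\ge(1-e^{-\epsilon/2})v(g)$. So (2) follows from \eqref{eq:right} and (1).
\end{proof}

\begin{lem}\label{lem:sets}
For each finitely generated subgroup $H$ of $G$ there is a constant $C_H$ with the following property. If $S\subset G$, $H\setminus S$ is infinite and $\cE_{1_S}\le M(1+\Delta)$, then
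\[
\sum_{g\in S}e^{-\Delta(g)/2}\le C_HM.
\]
\end{lem}
\begin{proof}
Fix a finite symmetric generating set of $H$, and let $c$ be the largest $c_h$ over its elements. Suppose that $U\subset S\cap G_L$ is finite and $|U|>16cML$.

Let $h$ be a generator and let $k\in G$. The set $S$ divides $(U\cup Uh)k$ into two parts, of sizes $i\le j$. By Lemma \ref{lem:poincare} and \eqref{eq:ball},
\[
\frac i2\le\frac{ij}{i+j}\le2M(1+cL)\le4cML .
\]
So $i<|U|/2$, and the larger part contains more than half of $Uk$ and more than half of $Uhk$. Thus the property $|Uk\cap S|>|U|/2$ passes from $k$ to $hk$. It holds for $k=e$, hence for all $k\in H$.

On the other hand $\cE_{1_S}(u)<\infty$ for all $u\in U$, so $Uk\cap S=\emptyset$ for all but finitely many $k\notin S$. This is a contradiction, since $H\setminus S$ is infinite. Therefore $|S\cap G_L|\le16cML$, and \eqref{eq:sum} finishes the proof.
\end{proof}

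\subsection{Invariant functions of the Maharam extension}

Fix one of the cases (a) and (b). Call $W\subset G$ \emph{small} if it is negligible in case (a), and if it is finite in case (b).

We average over group elements chosen at random, by one step forward and one step back. In case (a) the averages are of the kind used in \cite[Section 4]{BKV}. In case (b) we let the law of the forward step depend on the point, and this is why conservativity is enough.

\begin{lem}\label{lem:kernel}
There are probabilities $\kappa_n(z,\cdot)$ on $G$, measurable in $z\in\Omega$, such that:
\begin{enumerate}
\item If $z$ has law $m$ and $s$ has conditional law $\kappa_n(z,\cdot)$, then $sz$ has law $m$.
\item $\int\kappa_n(z,W)\,dm(z)\to0$ for every small $W$.
\item If $\theta$ is local and $r_\theta(s,x)$ is bounded for $s$ outside a small set, then there are a constant $C_\theta$ and functions $\epsilon_n\ge0$ with $\int\epsilon_n\,dm\to0$ such that
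\[
\kappa_n(z,J)\le C_\theta\,\kappa_n(\theta z,J)+\epsilon_n(z)\quad\text{for all }J\subset G.
\]
\end{enumerate}
\end{lem}
\begin{proof}
Let $E\subset G$ be finite and let $p(\cdot,z)$ be a positive probability on $E$. Put
\[
q(g,y)=p(g,g^{-1}y)\rho(g^{-1},y),\qquad D(y)=\sum_{g\in E}q(g,y).
\]
Choose $z$ with law $m$, then $g$ with law $p(\cdot,z)$, and put $y=gz$. The pair $(g,y)$ has law $q(g,y)\,dm(y)$. Given $z$ and $g$, choose $k\in E$ with probability $q(k,y)/D(y)$. Then $(k,y)$ has the same law as $(g,y)$, so $k^{-1}y$ has law $m$. Hence the conditional law of $s=k^{-1}g$ given $z$ satisfies (1). We take this law as $\kappa_n(z,\cdot)$, with $E=E_n$ and $p$ chosen as follows.

Let $\theta$ be as in (3), with small set $W$. As $\log\varphi$ is Lipschitz, \eqref{eq:local} gives $C\ge1$ with
\begin{equation}\label{eq:compare}
C^{-1}\le\rho(s,\theta z)/\rho(s,z)\le C\qquad(s\notin W).
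\end{equation}

\underline{Case (a)}: Take $E_n$ with $|E_nh\triangle E_n|/|E_n|\to0$ for all $h$, and take $p$ uniform. Then
\[
\kappa_n(z,J)=\frac1{|E_n|}\sum_{g\in E_n}\frac1{R_g(z)}\sum_{s\in J\cap E_n^{-1}g}\rho(s,z),\qquad R_g(z)=\sum_{s\in E_n^{-1}g}\rho(s,z).
\]
A given finite set lies in $E_n^{-1}g$ for a proportion of $g\in E_n$ tending to $1$. So by the Fact, for a.e.\ $z$, $R_g(z)\to\infty$ in probability when $g$ is uniform in $E_n$. This gives (2), by bounded convergence. It also shows that
\[
R_g(\theta z)\le CR_g(z)+\sum_{s\in W}\rho(s,\theta z)\le2CR_g(z)
\]
for all $g\in E_n$ except a proportion $\beta_n(z)\to0$. Thus (3) holds with $C_\theta=2C^2$ and $\epsilon_n(z)=\beta_n(z)+\kappa_n(z,W)$.

\underline{Case (b)}: Take $E_n\uparrow G$ and $p(g,z)=\rho(g,z)/Z_n(z)$, where $Z_n(z)=\sum_{g\in E_n}\rho(g,z)$. Then $q(k,y)=1/Z_n(k^{-1}y)$ and
\[
\kappa_n(z,s)=\sum_{g,k\in E_n,\ k^{-1}g=s}\frac{\rho(g,z)}{Z_n(z)\,Z_n(sz)\,D(gz)}.
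\]
By (b), \eqref{eq:compare} holds with $W=\emptyset$. The cocycle identity then shows that replacing $z$ by $\theta z$ changes each $\rho(g,uz)$, $u\in G$, by a factor of at most $C^2$. So the same holds for each of the four factors above, and (3) follows with $C_\theta=C^8$ and $\epsilon_n=0$.

The point $gz$ has law $D\,dm$, so the event $D(gz)<\delta$ has probability at most $\delta$. Therefore for fixed $s\in G$,
\[
\int\kappa_n(z,s)\,dm(z)\le\delta+\int\min\Bigl\{1,\frac1{\delta Z_n(sz)}\Bigr\}\,dm(z).
\]
The last integral tends to $0$ by the Fact. As $\delta>0$ is arbitrary, (2) follows.
\end{proof}

Let $\pi$ be a unitary representation of $G$ on a separable Hilbert space $\mathcal H$. Call a bounded measurable $F:\Omega\to\mathcal H$ \emph{equivariant} if $F(gz)=\pi(g)F(z)$ and $F$ is continuously differentiable in $t$, with uniformly bounded derivative.

\begin{lem}\label{lem:limit}
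Let $F$ be equivariant and let $W$ be small. Let $\Theta$ be a finite set of local maps such that each $r_\theta(s,x)$ is bounded for $s\notin W$. Then for a.e.\ $x$ there are $s_j\notin W$ such that the limits $r_\theta=\lim_jr_\theta(s_j,x)$ exist and
\[
F(\theta(x,t))=F(x,t+r_\theta)\qquad(\theta\in\Theta,\ t\in\bbR).
\]
\end{lem}
\begin{proof}
We may assume that $\Theta$ contains the identity. Fix $\delta>0$ and apply Lusin's theorem to $x\mapsto F(x,\cdot)\in C(\bbR,\mathcal H)$. We get a compact $X_0\subset\bbX$ and a compact interval $I$ such that $F$ is continuous on $X_0\times\bbR$ and $\Omega_0=X_0\times I$ has measure at least $1-\delta$. Put
\[
J(z)=\{s:\ s\theta z\notin\Omega_0\text{ for some }\theta\in\Theta\}.
\]
A local map distorts $m$ by a bounded factor. So parts (3) and (1) of Lemma \ref{lem:kernel} give $\limsup_n\int\kappa_n(z,J(z))\,dm\le C\delta$, with $C$ independent of $\delta$. By part (2), for every finite $E\subset G$ the set of $z$ with $G=J(z)\cup W\cup E$ has measure at most $C\delta$. Letting $E\uparrow G$, we see that for $z$ outside a set of measure at most $C\delta$ there are distinct $s_j\notin J(z)\cup W$.

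Fix such a $z$. Pass to a subsequence along which $s_jz\to z_*\in\Omega_0$ and all the limits $r_\theta$ exist. The points $s_jx$ and $s_j\theta x$ differ only on a set $s_jH$, with $H$ finite, and these sets leave every finite subset of $G$. By \eqref{eq:local}, $s_j\theta z\to z_*+r_\theta$. Since $\pi$ is unitary, for every $u\in\bbR$,
\[
\|F(\theta z+u)-F(z+r_\theta+u)\|=\|F(s_j\theta z+u)-F(s_jz+r_\theta+u)\|\longrightarrow0 .
\]
As $\delta$ is arbitrary, the lemma follows.
\end{proof}

If $\Psi$ is a bounded $\mathcal H$-valued random variable and $B_i$ are independent events with probabilities $p_i>0$, then
\begin{equation}\label{eq:bessel}
\sum_ip_i\,\|\bbE(\Psi\mid B_i)-\bbE\Psi\|^2\le\|\Psi\|_\infty^2 .
\end{equation}
This is Bessel's inequality for the orthogonal functions $(1_{B_i}-p_i)/\sqrt{p_i}$. In the next proof it yields the special case that we need of the zero-one law of Aldous and Pitman \cite{AP}.

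\begin{lem}\label{lem:swap}
Let $F$ be equivariant. Then $F\circ\sigma_{hk}=F$ on $\Omega$ for all $h\ne k$. If $F$ does not depend on $t$, then $F$ is a.e.\ constant.
\end{lem}
\begin{proof}
\underline{Case (a)}: Let $\epsilon>0$. By Lemma \ref{lem:negligible}(2), $|r_{\sigma_{hk}}(s,x)|\le\epsilon$ for $s$ outside a negligible set. By Lemma \ref{lem:limit}, $F(\sigma_{hk}z)=F(z+r)$ for some $|r|\le\epsilon$. Letting $\epsilon\to0$ proves the first assertion.

Next, $\sum_g\min_aP_g(a)=\infty$. Otherwise Lemma \ref{lem:negligible}(1) would make each set $\{g:P_g(a)=\min_bP_g(b)\}$ negligible, and these sets cover $G$.

Suppose that $F$ does not depend on $t$. Fix $h\in G$, symbols $a\ne b$, and a cylinder $B$ not involving $h$. Put $u_a=\bbE(F\mid B,x_h=a)$ and $u_b=\bbE(F\mid B,x_h=b)$. For $k\neq h$ not involved in $B$, the first assertion gives
\[
w_k:=\bbE(F\mid B,x_h=a,x_k=b)=\bbE(F\mid B,x_h=b,x_k=a).
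\]
By \eqref{eq:bessel}, both $\sum_kP_k(b)\|w_k-u_a\|^2$ and $\sum_kP_k(a)\|w_k-u_b\|^2$ are finite. Hence $u_a=u_b$. As $B$ is arbitrary, $F$ does not depend on $x_h$. By Kolmogorov's zero-one law it is constant.

\underline{Case (b)}: Now Lemma \ref{lem:limit} applies to all local maps. If $F$ does not depend on $t$, it is therefore invariant under them, hence constant. In particular the action on $\bbX$ is ergodic.

For general $F$, the closed group of periods of $F(x,\cdot)$ is a $G$-invariant function of $x$. So it is a.e.\ equal to a fixed closed subgroup $\Gamma\subset\bbR$. Fix $a\ne b$, and let $\theta_h$ exchange the symbols $a$ and $b$ at the site $h$. By Lemma \ref{lem:limit}, for a.e.\ $x$ with $x_h=a$ there is a unique $\alpha_h(x)\in\bbR/\Gamma$ with
\[
F(\theta_h(x,t))=F(x,t+\alpha_h(x))\quad\text{for all }t.
\]
The function $\alpha_h$ is measurable, since its graph is. Let $\tau$ be a local map not involving $h$, and apply Lemma \ref{lem:limit} to $\{\theta_h,\tau,\theta_h\tau\}$. The limits are taken along one sequence, so $r_{\theta_h\tau}=r_{\theta_h}+r_\tau$ and
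\[
F(\theta_h\tau z)=F(z+r_{\theta_h}+r_\tau)=F(\tau z+r_{\theta_h}).
\]
Thus $\alpha_h\circ\tau=\alpha_h$, and $\alpha_h$ is constant by Kolmogorov's law. Since $g\theta_h=\theta_{gh}g$, this constant $\alpha$ does not depend on $h$.

If $x_h=a$ and $x_k=b$, then $z_0=\theta_kz$ has the symbol $a$ at both sites, and
\[
F(\sigma_{hk}z)=F(\theta_hz_0)=F(z_0+\alpha)=F(\theta_kz_0)=F(z).
\]
As $a$ and $b$ were arbitrary, the first assertion follows.
\end{proof}

\subsection{The proof of type ${\rm III}_1$}

The next lemma takes the place of a computation of the ratio set. Related criteria appear in \cite{DL,BV1}. For symbols $a\ne b$ write $\ell_{ab}(g)=\log(P_g(b)/P_g(a))$.

\begin{lem}\label{lem:pairs}
Suppose that some equivariant $F$ is not a.e.\ constant. Then there is $\epsilon>0$ with the following property. Let $a\ne b$, and let $(h_i,k_i)$ be disjoint pairs of sites such that $d_i=\ell_{ab}(h_i)-\ell_{ab}(k_i)$ satisfies $|d_i|\le\epsilon$. Then
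\[
\sum_iP_{h_i}(a)P_{k_i}(b)\,d_i^2<\infty .
\]
\end{lem}
\begin{proof}
By Lemma \ref{lem:swap}, $F$ depends on $t$. So for some cylinder $B$ the $C^1$ function $u(t)=\bbE(F(\cdot,t)\mid B)$ is not constant. Near a point where $u'\ne0$ we find a bounded open interval $I$ and $c,\epsilon>0$ such that
\begin{equation}\label{eq:slope}
\|u(t+d)-u(t)\|\ge c|d|\qquad(t\in I,\ |d|\le\epsilon).
\end{equation}
Discard the finitely many pairs which meet the sites of $B$. Put $p_i=P_{h_i}(a)P_{k_i}(b)$ and
\[
u_i(t)=\bbE(F(\cdot,t)\mid B,\,x_{h_i}=a,\,x_{k_i}=b),
\]
and define $\tilde u_i$ in the same way with $a$ and $b$ exchanged. On $[x_{h_i}=a,x_{k_i}=b]$ we have $\log\sigma_{h_ik_i}'=d_i$. So Lemma \ref{lem:swap} gives $\tilde u_i(t+d_i)=u_i(t)$, and
\[
\|u(t+d_i)-u(t)\|\le\|u(t+d_i)-\tilde u_i(t+d_i)\|+\|u_i(t)-u(t)\|.
\]
By \eqref{eq:bessel}, the sums $\sum_ip_i\|u_i(t)-u(t)\|^2$ and $\sum_ip_ie^{d_i}\|\tilde u_i(t)-u(t)\|^2$ are bounded in $t$. Integrating them over $I+[-\epsilon,\epsilon]$, we obtain
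\[
\sum_ip_i\int_I\|u(t+d_i)-u(t)\|^2\,dt<\infty .
\]
Now apply \eqref{eq:slope}.
\end{proof}

Let $\Lambda$ be the compact set of limit points of $P_g$ as $g\to\infty$.

\begin{lem}\label{lem:connected}
If $G$ has one end, or is amenable and not locally finite, then $\Lambda$ is connected.
\end{lem}
\begin{proof}
Otherwise $\Lambda$ is the union of two non-empty compact sets $\Lambda_1,\Lambda_2$ at distance $3\delta>0$ in the metric $\|\sqrt\nu-\sqrt{\nu'}\|$. Let $S$ be the set of $g$ with $P_g$ within $\delta$ of $\Lambda_1$. Both $S$ and its complement are infinite. For all but a finite number $N$ of the elements $g\notin S$, $P_g$ is within $\delta$ of $\Lambda_2$. Hence $\cE_{1_S}\le2N+\delta^{-2}\Delta$. This is impossible if $G$ has one end.

Let $G$ be amenable, with an infinite finitely generated subgroup $H_0$. Since $\cE_{1_S}$ is finite on the generators of $H_0$, only finitely many cosets $H_0k$ meet both $S$ and its complement. So either some coset is disjoint from $S$, or finitely many cosets cover $G\setminus S$. In both cases $H_0k\setminus S$ is infinite for some $k$. Lemma \ref{lem:sets} with $H=\langle H_0,k\rangle$, followed by Lemma \ref{lem:negligible}(1), shows that $S$ is negligible. By symmetry so is $G\setminus S$, contrary to conservativity.
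\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:G}]
Let $Y$ be an ergodic probability preserving $G$-space, with Koopman representation $\pi$ on $\mathcal H=L^2(Y)$. A bounded invariant function on $\bbX\times Y$ defines an equivariant $F$ which does not depend on $t$. By Lemma \ref{lem:swap}, $F$ is a constant vector. This vector is $\pi$-invariant, so it is a constant function on $Y$. This proves weak mixing.

Now make the further assumption on $G$. If $\nu$ is strictly positive and $\sum_g\|P_g-\nu\|^2<\infty$, then $P\sim\nu^G$ by Kakutani's theorem, and the type is ${\rm II}_1$.

Suppose that the action is not of stable type ${\rm III}_1$. We have to find such a $\nu$. For some $Y$ there is a non-constant bounded invariant function on $\Omega\times Y$. Convolving it in $t$ with a smooth approximate identity gives a non-constant equivariant $F$. Let $\epsilon$ be as in Lemma \ref{lem:pairs}.

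\smallskip
\underline{Step 1: $P_g$ converges as $g\to\infty$.} Otherwise $\Lambda$ is uncountable by Lemma \ref{lem:connected}, so uncountably many of its points have the same support. For some $a\ne b$ in this support, $\log(\nu(b)/\nu(a))$ takes uncountably many values at these points. So there are two of them, $\nu$ and $\nu'$, at which the values differ by some $d\in(0,\epsilon)$. Choose disjoint pairs with $P_{h_i}\to\nu$ and $P_{k_i}\to\nu'$. The terms of the series in Lemma \ref{lem:pairs} tend to $\nu(a)\nu'(b)d^2>0$, a contradiction. Write $\nu=\lim_gP_g$.

\smallskip
\underline{Step 2: $\nu$ is strictly positive.} This is clear in case (b). In case (a), suppose that $\nu(a)=0$ and choose $b$ with $\nu(b)>0$. Put $\eta=\epsilon/4$ and partition $G$ into the finite sets
\[
I_j=\{g:\ e^{-(j+1)\eta}<P_g(a)\le e^{-j\eta}\},\qquad j\ge0 .
\]
Call $j$ \emph{light} if $|I_j|<e^{j\eta}$. We claim that for all large $j$, at least one of $j$ and $j+2$ is light.

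If neither is, we can form $\lceil e^{j\eta}\rceil$ disjoint pairs $(h,k)\in I_j\times I_{j+2}$. Since $P_g(b)\to\nu(b)$, for large $j$ these satisfy
\[
\eta/2\le|\ell_{ab}(h)-\ell_{ab}(k)|\le\epsilon,\qquad P_h(a)P_k(b)\ge\tfrac12\nu(b)e^{-(j+1)\eta}.
\]
They contribute at least $\nu(b)e^{-\eta}\eta^2/8$ to the series in Lemma \ref{lem:pairs}. Infinitely many such $j$, taken at least $3$ apart, would make that series diverge. This proves the claim.

If $j$ is light, then $\sum_{g\in I_j}P_g(a)^2\le e^{-j\eta}$.

If $j+2$ is light, put $S=I_0\cup\dots\cup I_{j+1}$. Suppose that exactly one of $h$ and $gh$ lies in $S$, and that neither lies in $I_{j+2}$. Then
\[
\bigl|\sqrt{P_{gh}(a)}-\sqrt{P_h(a)}\bigr|^2\ge e^{-(j+2)\eta}(1-e^{-\eta/2})^2 .
\]
Hence, with $C$ depending only on $\eta$,
\[
\cE_{1_S}(g)\le2|I_{j+2}|+\frac{e^{(j+2)\eta}}{(1-e^{-\eta/2})^2}\,\Delta(g)\le Ce^{j\eta}(1+\Delta(g)).
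\]
As $S$ is finite, Lemma \ref{lem:sets} applies with a fixed infinite finitely generated subgroup $H$. It gives
\[
\sum_{g\in I_j}P_g(a)^2e^{-\Delta(g)/2}\le e^{-2j\eta}\cdot C_HCe^{j\eta}=C_HCe^{-j\eta}.
\]
Summing over $j$, we get $\sum_{g\in G}P_g(a)^2e^{-\Delta(g)/2}<\infty$. By Lemma \ref{lem:negligible}(1), $G$ is negligible, contrary to conservativity.

\smallskip
\underline{Step 3: $\sum_g\|P_g-\nu\|^2<\infty$.} Fix $a\ne b$ and put $f(g)=\ell_{ab}(g)-\log(\nu(b)/\nu(a))$, so that $f(g)\to0$. Suppose that $\sum_gf(g)^2=\infty$. Outside any given finite set we can choose finitely many sites $h$ with $0<|f(h)|<\epsilon/2$ and $\sum f(h)^2\ge1$. We can then give each of them a new partner $k$ with $|f(k)|\le|f(h)|/2$. Repeating this produces disjoint pairs with $|d_i|\le\epsilon$ and $\sum_id_i^2=\infty$. By Steps 1 and 2 the marginals are bounded below, so this contradicts Lemma \ref{lem:pairs}.

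Thus $f\in\ell^2(G)$ for all $a\ne b$. Since $P_g(a)=(1+\sum_{b\ne a}e^{\ell_{ab}(g)})^{-1}$ is a Lipschitz function of the numbers $\ell_{ab}(g)$, we get $\sum_g\|P_g-\nu\|^2<\infty$.
\end{proof}

\section{A conservative shift which is not ergodic}\label{sec:example}

In this section we construct a group with one end, and a conservative shift over it, for which both conclusions of Theorem \ref{thm:G} fail.

\subsection{Profiles and cubes}

A \emph{profile} on a countable group $K$ is a function $v:K\to[0,1]$ with $\cE_v(g)<\infty$ for all $g$. It is enough to check this on generators. Put $(gv)(h)=v(g^{-1}h)$. The \emph{cube} of $v$ is
\[
[v]=\{x\in\{0,1\}^K:\ x_h=v(h)\text{ whenever }v(h)\in\{0,1\}\},
\]
so that $g[v]=[gv]$. Let $P^v$ be the product measure with $P^v_h(1)=\sin^2(\pi v(h)/2)$.

The measure \emph{associated} with $v$ is $P=P^{\tilde v}$, where $\tilde v:K\to(0,1)$ is any function with $\tilde v-v\in\ell^2(K)$. By Kakutani's theorem $P$ is non-singular for the shift, and its class does not depend on $\tilde v$. If $\xi$ is a profile with $\xi-v\in\ell^2(K)$, then the probabilities of violating the individual constraints of $[\xi]$ are summable. Therefore:
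\begin{itemize}
\item $P([\xi])>0$, and the restriction of $P$ to $[\xi]$ is equivalent to $P^\xi$;
\item almost every $x$ lies in the cube of a finite modification of $v$.
\end{itemize}

\subsection{The inductive definition of the group}

We define countable groups $K_0\subset K_1\subset\cdots$ and profiles $v_n$ on $K_n$. The profile $v_{n+1}$ will extend $v_n$, and outside $K_n$ it will be invariant under left multiplication by $K_n$. Put $U_n=\bigcup_{g\in K_n}g[v_n]$.

Call a profile $\xi$ on $K_n$ \emph{admissible} if $\xi-v_n\in\ell^2(K_n)$ and $\sup_g|gK_0\cap\operatorname{supp}\xi|<\infty$. Call a set \emph{cubical} if it is a countable union of admissible cubes, up to a null set of the associated measure. Translates and finite modifications of admissible profiles are admissible. A non-empty intersection $[\xi]\cap[\xi']$ of admissible cubes is an admissible cube: take $\xi$ where $\xi\in\{0,1\}$ and $\xi'$ elsewhere. So cubical sets are closed under translations, countable unions and finite intersections. We require:
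\begin{enumerate}
\item[(i)] $v_n$ is admissible;
\item[(ii)] $g[v_n]\cap[v_n]=\emptyset$ for $g\in K_n\setminus K_0$;
\item[(iii)] the complement of $U_n$ is cubical.
\end{enumerate}
By (i), cylinders are cubical. Since admissible cubes have positive measure, an admissible cube which meets $U_n$ in a null set is disjoint from it.

\underline{Base of the induction}: Take $K_0=\bbZ$ and $v_0=0$.

\underline{The inductive step}: Write $K,v,U$ for $K_n,v_n,U_n$, and $K',v',U'$ for the next stage. We take an amalgamated product $K'=K*_CL$ and functions $\xi_\gamma:K\to[0,1]$, $\gamma\in L\setminus C$, such that
\begin{equation}\label{eq:xi}
\xi_{c\gamma c'}(k)=\xi_\gamma(c'k)\quad(c,c'\in C),\qquad[\xi_\gamma]\cap U=\emptyset .
\end{equation}
A reduced word for $g\in K'\setminus K$ ends in $\gamma k$, with $\gamma\in L\setminus C$ and $k\in K$. The pair $(\gamma,k)$ is unique up to replacement by $(c\gamma c',c'^{-1}k)$. Put $v'(g)=\xi_\gamma(k)$, and put $v'=v$ on $K$. Then $v'$ is left $K$-invariant outside $K$ and left $L$-invariant outside $LK$. We use two kinds of step.

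\underline{Step A, for a given $w\in K$ of infinite order}: Let $L=PSL_2(\bbZ)$, which is generated by $y\mapsto y+1$ and $\iota:y\mapsto-1/y$. Identify the first generator with $w$, so that $C=\langle w\rangle$ is the stabilizer of $\infty$.

By (i) there is $N$ such that points of $U$ have at most $N$ ones in each coset $gK_0$. Fix $J\subset K_0$ with $|J|=N+1$. Let $\xi$ equal $1$ on $J\cup w^{-1}J$ and $v$ elsewhere. Define $\psi(j,k)=\xi(w^{-j}k)$ for $j\in\bbZ$, interpolate linearly in the first variable, and put
\[
\xi_\gamma(k)=\psi(\gamma^{-1}\infty,k).
\]
The first half of \eqref{eq:xi} follows from $\psi(y-1,k)=\psi(y,wk)$. If $\gamma^{-1}\infty\in[j,j+1]$ then $\xi_\gamma=1$ on $w^jJ$, which gives the second half.

To see that $v'$ is a profile, let $R$ be a set of representatives of the cosets $Ck$ in $K$. Then
\[
\cE_{v'}(\iota)=\sum_{\gamma\in L}\sum_{k\in R}|v'(\iota\gamma k)-v'(\gamma k)|^2 .
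\]
Since $v'(\iota w^jk)=\xi(w^jk)$, the terms with $\gamma\in C$ or $\iota\gamma\in C$ contribute $2\|\xi-v\|_2^2$. For any other $\gamma$, the reduced fractions $\gamma^{-1}\infty=p/q$ and $(\iota\gamma)^{-1}\infty=p'/q'$, with $q,q'>0$, satisfy $|pq'-p'q|=1$. So they lie in a common interval $[j,j+1]$, at distance $1/(qq')$. Each triple $(j,q,q')$ arises from at most two $\gamma$. These terms therefore contribute at most $2\cE_\xi(w)\sum_{q,q'\ge1}(qq')^{-2}<\infty$.

\underline{Step B, for a given admissible $\xi$ with $[\xi]\cap U=\emptyset$}: Let $C$ be trivial, let $L=\bbZ$, and let $\xi_\gamma=\xi$ for all $\gamma\in L\setminus C$. The function which equals $\xi$ on $K$ and $v'$ elsewhere is $L$-invariant. It differs from $v'$ by an element of $\ell^2(K')$, so $v'$ is a profile.

\begin{lem}\label{lem:step}
Both steps preserve {\rm(i)--(iii)}. Moreover, let $Y$ be the set of points which satisfy the constraints of $[v']$ outside $K$. If $x\in Y$ and $x|_K\notin U$, then $x\notin U'$.
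\end{lem}
\begin{proof}
On each coset $gK$, the function $v'$ is a translate of $v$ or of some $\xi_\gamma$. The support of $\xi_\gamma$ lies in the union of two translates of the support of $\xi$. This gives (i).

Call $gK$ a \emph{root} of $x$ if $(g^{-1}x)|_K\in U$. By \eqref{eq:xi}, a coset $gK\ne K$ on which $x$ satisfies the constraints of $[v']$ is not a root of $x$. Put
\[
V=\bigcup_{k\in K}k[v']=\{x\in Y:x|_K\in U\}.
\]
Then $U'=\bigcup_ggV$, and $gK$ is a root of every point of $gV$. If $x\in Y$ and $x|_K\notin U$, then $x$ has no root, which proves the last assertion. If $x\in[v']\cap g[v']$, then $gK$ is a root of $x$, so $g\in K$, and $g\in K_0$ by induction. This gives (ii).

The complement of $V$ is cubical. Indeed, the complement of $Y$ is a countable union of cylinders, and $Y\setminus V$ is obtained from (iii) for $K$ by extending the profiles by $v'$. Let $\zeta$ be a finite modification of $v'$. Only finitely many cosets can be roots of points of $[\zeta]$. So $[\zeta]\setminus U'$ is the intersection of $[\zeta]$ with the complements of finitely many sets $gV$, and is cubical. The cubes $[\zeta]$ with modified values in $\{0,1\}$ form a countable cover of almost all points, which gives (iii).
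\end{proof}

\subsection{Definition of the product measure}

At each stage $n$, fix countably many admissible profiles whose cubes cover the complement of $U_n$ as in (iii). By Lemma \ref{lem:step}, if such a profile is extended by $v_m$, $m>n$, then its cube is disjoint from $U_m$. We can therefore order the steps so that:
\begin{itemize}
\item each of these profiles, suitably extended, is used in a later Step B;
\item each element of infinite order in each $K_n$ is used in two later Steps A.
\end{itemize}
Let $G=\bigcup_nK_n$ and let $v$ be the common extension of the $v_n$. It is a profile, because it is left $K_n$-invariant outside $K_n$. Let $P$ be the associated measure.

\begin{thm}\label{thm:example}
The group $G$ has one end. Its shift action on $(\{0,1\}^G,P)$ is non-singular and conservative, but not ergodic. It has an ergodic component of positive measure which is of type ${\rm II}_\infty$.
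\end{thm}
\begin{proof}
An infinite group has one end if and only if each of its actions on a tree, without inversions and with finite edge stabilizers, fixes a vertex \cite[Theorem IV.6.10]{DD}. Consider such an action of $G$. Elements of finite order fix vertices. An element $w$ of infinite order lies in a subgroup $PSL_2(\bbZ)*_{\langle w\rangle}PSL_2(\bbZ)$. This is the cocompact Fuchsian group of signature $(0;2,2,3,3)$, which has one end. So $w$ fixes a vertex, and this vertex is unique because edge stabilizers are finite. For any $g\in G$, each of $w$, $g$ and $wg$ fixes a vertex, so $w$ and $g$ have a common fixed vertex \cite[I.6.5]{Se}. Hence $G$ fixes a vertex, and $G$ has one end.

Almost every $x$ satisfies the constraints of $[v]$ outside some $K_n$. If $x|_{K_n}\in U_n$, then $x$ lies in a translate of $[v]$, and $v$ is fixed by $K_0$. Otherwise, almost surely, $x\in[\xi]$, where $\xi$ is one of the chosen profiles extended by $v$. By Step B, $\xi$ is fixed by an element of infinite order. So almost all points are covered by countably many cubes, each carrying a probability which is equivalent to the restriction of $P$ and invariant under an infinite cyclic subgroup. By Poincar\'e recurrence the action is conservative.

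The invariant set $U_\infty=\bigcup_gg[v]$ has positive measure. Let $\zeta$ equal $1$ at $e$ and $v$ elsewhere. By Lemma \ref{lem:step}, every $x\in[\zeta]$ has $x|_{K_n}\notin U_n$ for all $n$. Thus $[\zeta]$ has positive measure and is disjoint from $U_\infty$, and the action is not ergodic.

By (ii), $U_\infty$ is the disjoint union of the infinitely many cubes $g[v]$, $g\in G/K_0$. The sum of the corresponding measures $P^{gv}$ is infinite, $\sigma$-finite, invariant, and equivalent to $P$ on $U_\infty$. Since $v$ is constant on each coset $K_0h$, the action of $K_0$ on $([v],P^v)$ is an i.i.d.\ shift. It is non-trivial, because Step A for a generator of $K_0$ produces values of $v$ in $(0,1)$. Hence the action of $G$ on $U_\infty$ is ergodic, non-atomic and of type ${\rm II}_\infty$.
\end{proof}

\begin{rem*}
The group $G$ is not finitely generated. We do not decide whether the dichotomy can fail over a finitely generated group with one end, or for an ergodic shift over a group with one end.
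\end{rem*}

\end{document}
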